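# Noetherian domains with unequal left and right Krull dimensions, and with Krull dimension exceeding global dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a left and right noetherian domain with left Krull dimension 3 and right Krull dimension 2. We construct another with global dimension 2 and Krull dimension 3 on both sides. Both gaps can be made arbitrarily large. The examples are finitely generated complex algebras of finite Gelfand–Kirillov dimension.

## 1. Introduction

Throughout, a *noetherian* ring is left and right noetherian, and modules are left modules unless stated otherwise. Krull dimension is that of Gabriel and Rentschler. Thus $\operatorname{Kdim}0=-1$, and for $d\ge0$ we have $\operatorname{Kdim}N\le d$ if, in every descending chain of submodules of $N$, all but finitely many factors have Krull dimension less than $d$.

Two long-standing questions concern this invariant; see [MR, Chapter 6] and [GW, Chapter 15 and Appendix].

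1. **Krull symmetry.** Is $\operatorname{lKdim}R=\operatorname{rKdim}R$ for every noetherian ring $R$?
2. **Krull versus global dimension.** Is $\operatorname{lKdim}R\le\operatorname{gldim}R$ for every noetherian ring $R$ of finite global dimension?

### Previous results

Krull symmetry holds when one of the two dimensions is zero. It also holds for fully bounded noetherian rings, and hence for noetherian PI rings, by work of Krause and Jategaonkar (see [GW, Chapter 15]).

The inequality in Question 2 is known for:

- hereditary noetherian rings (Chatters [Ch]);
- noetherian PI rings (Goodearl–Small [GS], extending the semiprime case of Resco–Small–Stafford);
- fully bounded noetherian algebras over uncountable fields (Brown–Warfield [BW]);
- Auslander-regular rings (Roos, Björk and Levasseur; see [Le]).

Jategaonkar [Ja] showed that one-sided noetherian rings can violate the one-sided inequality.

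Other asymmetries of two-sided noetherian rings have been obtained from idealizers [St, Ro, Si]. Recently Shaul [Sh] showed that finiteness of self-injective dimension is not symmetric; his ring has Krull dimension 1 on both sides. To my knowledge, Questions 1 and 2 have remained open.

### New results

We answer both questions negatively. Let $d,e$ be integers with $2\le d<e\le 2d-1$.

**Theorem A.** *There is a noetherian domain $R$ with*
$$\operatorname{rKdim}R=d,\qquad \operatorname{lKdim}R=e,\qquad d\le\operatorname{gldim}R\le d+1 .$$
*If $e\le 2d-2$, then $\operatorname{gldim}R=d$.*

**Theorem B.** *There is a noetherian domain $S$ with*
$$\operatorname{gldim}S=d,\qquad \operatorname{lKdim}S=\operatorname{rKdim}S=e .$$

*Both $R$ and $S$ can be taken to be finitely generated $\mathbb C$-algebras of finite Gelfand–Kirillov dimension.*

The case $(d,e)=(2,3)$ gives the examples in the abstract. By [Ch], global dimension 2 is the smallest possible in Theorem B. For $(d,e)=(3,4)$, the single ring $R$ answers both questions.

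### The idea

Our construction shares its use of dense orbits with the work of Nevins and Sierra [NS] on naïve blowups. These are subrings of a skew extension of the function field of a projective variety. Whole projective families of their point modules collapse to single objects, and density of orbits keeps the rings noetherian. We use no theorem of [NS], but we arrange a similar collapse for ungraded modules.

We build a ring with a family of modules parametrized by an abelian variety $X$. We then pass to a subring over which all members of the family contain the same one-dimensional module. The subring is noetherian because $X$ is projective and certain orbits are dense.

Next we adjoin translations of $X$. They have no periodic points, so they do not raise the dimension of the large ring. But they fix the one-dimensional module, so they raise the Krull dimension of the subring, in line with the height principle of Goodearl and Lenagan [GL]. Finally, we arrange for the collapse to occur on one side only.

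### Standard facts

**(F1)** For a noetherian module $N$ and a submodule $N'$, we have $\operatorname{Kdim}N=\max(\operatorname{Kdim}N',\operatorname{Kdim}N/N')$. If there is a strictly order-preserving map from the submodules of $M$ to the submodules of a noetherian module $N$, possibly over another ring, then $M$ is noetherian and $\operatorname{Kdim}M\le\operatorname{Kdim}N$. [MR, §§6.1–6.2]

**(F2)** A skew Laurent extension $\Lambda[z^{\pm1};\theta]$ of a left noetherian ring is left noetherian. Its left Krull and left global dimensions exceed those of $\Lambda$ by at most one. [MR, 1.4.5, 6.5.4, 7.5.3]

**(F3)** The left, right and weak global dimensions of a noetherian ring agree. If this number is finite, it is the projective dimension of some simple module. [MR, §7.1]

**(F4)** Commutative regular noetherian rings of finite dimension are Auslander-regular. This property passes to skew polynomial extensions by automorphisms [Ek, Theorem 4.2] and to Ore localizations at regular elements [ASZ, Proposition 2.1]. An Auslander-regular ring has Krull dimension at most its global dimension [Le, §4].

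## 2. The construction

Fix integers $1\le r\le n$. Let $X$ be a complex abelian variety of dimension $n$. Put $G=X\times\mathbb C^\times$, let $w$ be the coordinate on $\mathbb C^\times$, and let $Q=\mathbb C(G)=\mathbb C(X)(w)$. Subvarieties are closed and irreducible.

Choose $x_0,\dots,x_r\in X$ such that every nontrivial integer combination of them generates a Zariski dense subgroup. To do this, write $X=\mathbb R^{2n}/\mathbb Z^{2n}$, choose all the coordinates so that together with $1$ they are linearly independent over $\mathbb Q$, and apply Kronecker's theorem.

Choose multiplicatively independent numbers $\lambda,q,q_0,\dots,q_r\in\mathbb C^\times$, for instance distinct primes. Define elements of $G$ by
$$\rho=(0,q),\qquad \tau=(x_0,q_0),\qquad \sigma_i=(x_i,q_i)\quad(1\le i\le r).$$
They generate a free abelian group $\Gamma$ of rank $r+2$, which acts on $Q$ by $\gamma(f)(g)=f(\gamma g)$.

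Embed $X$ in a projective space with coordinates $z_0,\dots,z_k$, and put
$$U=\Big\{(x,w)\in G:\ \sum_i z_i(x)w^i\ne0\Big\}.$$
This is an affine open subset of $G$, being the complement of a relative hyperplane in a projective $\mathbb C[w^{\pm1}]$-scheme. It meets every fibre $\{x\}\times\mathbb C^\times$, and so does each of its translates.

Let $D\subset Q$ be the ring generated by all $\mathcal O(\gamma U)$ with $\gamma\in\Gamma$. It is $\Gamma$-stable and contains $w^{\pm1}$.

**Lemma 2.1.**

(a) *$D$ is a regular noetherian domain of dimension $n+1$. Its primes $\mathfrak p$ correspond to the subvarieties $V\subseteq G$ that meet every $\gamma U$, and $D_{\mathfrak p}=\mathcal O_{G,V}$. In particular, each $Z\times\mathbb C^\times$, for a subvariety $Z\subseteq X$, gives a prime. We call these primes* vertical.

(b) *If $\gamma\in\Gamma\setminus\langle\rho\rangle$, then $\gamma$ fixes no ideal of $D$ other than $0$ and $D$. A prime fixed by a nontrivial power of $\rho$ is vertical. Vertical primes are fixed by $\rho$ and have height at most $n$.*

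(c) *If $\mathfrak p$ is vertical, then $(D/\mathfrak p)^\rho=\mathbb C$.*

(d) *If $f\in Q^\times$ and $\tau(f)=\mu f$ with $\mu\in\mathbb C$, then $f\in\mathbb Cw^i$ and $\mu=q_0^i$ for some $i\in\mathbb Z$.*

*Proof.* (a) Since $G$ is separated, the finite intersections $U'=U\cap\gamma_1U\cap\dots\cap\gamma_mU$ are affine, and $D$ is the directed union of the rings $\mathcal O(U')$. This gives the description of the primes and local rings.

Every ideal of $\mathcal O(U')$ is generated by its intersection with $\mathcal O(U)$. The same therefore holds for $D$, so $D$ is noetherian. Its local rings are regular. The countable intersection $\bigcap_\gamma\gamma U$ contains a closed point of $G$, so $\dim D=n+1$.

(b) Let $H$ be the Zariski closure of $\langle\gamma\rangle$. It surjects onto both $X$ and $\mathbb C^\times$. If $H\cap\mathbb C^\times$ were finite, then $H$ would be complete and could not surject onto $\mathbb C^\times$. Hence $H=G$.

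If $\gamma$ fixes a proper ideal $I$, then a nontrivial power of $\gamma$ fixes a minimal prime over $I$. The corresponding subvariety is stable under a dense subgroup of $G$, so it is $G$, and $I=0$. The remaining assertions hold because each nontrivial power of $\rho$ generates a dense subgroup of $\{0\}\times\mathbb C^\times$.

(c) Let $\mathfrak p$ correspond to $Z\times\mathbb C^\times$. An invariant $f\in D/\mathfrak p\subset\mathbb C(Z)(w)$ lies in $\mathbb C(Z)$, since $q$ is not a root of unity. By (a), for each $x\in Z$ the function $f$ is regular on $Z\times\mathbb C^\times$ at the generic point of $\{x\}\times\mathbb C^\times$. Since $f$ does not depend on $w$, it is regular on $Z$ at $x$. As $Z$ is projective, $f$ is constant.

(d) The divisor of $f$ is $\tau$-stable, so it is zero by the density proved in (b). Thus $f$ is a unit of $\mathcal O(G)=\mathbb C[w^{\pm1}]$. ∎

Form the iterated skew Laurent extensions
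$$C=D[u^{\pm1}]\ \subset\ A=C[t^{\pm1}]\ \subset\ B=A[s_1^{\pm1},\dots,s_r^{\pm1}],$$
where, for $f\in D$,
$$uf=\rho(f)u,\qquad tf=\tau(f)t,\qquad s_if=\sigma_i(f)s_i,\qquad ut=\lambda tu,$$
and the $s_i$ commute with $u$, with $t$ and with each other. These rings are noetherian domains. Put
$$E=\mathbb C[s_1^{\pm1},\dots,s_r^{\pm1}],\qquad \alpha=(t-1)(u-1),\qquad\beta=(u-1)(t-1).$$
Each $\delta\in\{\alpha,\beta,u-1\}$ commutes with $E$. Hence
$$\boxed{R_\delta=E+B\delta}$$
is a subring of $B$ in which $B\delta$ is a two-sided ideal. **Our examples are $R=R_\alpha$ and $S=R_{u-1}$.**

### Passing to the opposite side

Replacing $\rho,\tau,\sigma_i,\lambda$ by their inverses preserves our hypotheses and leaves $D$ unchanged. Denote the resulting rings by bars. The defining relations give an isomorphism $B^{\rm op}\cong\overline B$ that fixes $D,u,t,s_i$.

There is also a ring isomorphism
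$$\varphi:E+B\delta\to E+\delta B,\qquad a+b\delta\mapsto a+\delta b .$$
It is well defined and multiplicative because it is characterized by $\delta y=\varphi(y)\delta$ in the domain $B$. Passing to the opposite ring reverses the two factors of $\alpha$ and of $\beta$. Therefore
$$R_\alpha^{\rm op}\cong\overline R_\beta,\qquad R_\beta^{\rm op}\cong\overline R_\alpha,\qquad R_{u-1}^{\rm op}\cong\overline R_{u-1}.\tag{1}$$
So it suffices to study left modules over the three rings $R_\delta$.

## 3. The dimensions of $B$

The ring $B$ is a crossed product $D*\Gamma$. We use the same notation for its subrings corresponding to subgroups of $\Gamma$, and for their Ore localizations at stable multiplicative subsets of $D$.

**Lemma 3.1.** $\operatorname{gldim}(Q*\Gamma)\le r+1$.

*Proof.* Let $\Lambda=Q*\langle\rho,\tau\rangle$. By (F2) and (F3), it suffices to show that $\operatorname{Tor}_2^\Lambda(M,N)=0$ for every right module $M$ and left module $N$.

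The operators $y\otimes v\mapsto yu^{-1}\otimes uv$ and $y\otimes v\mapsto yt^{-1}\otimes tv$ on $M\otimes_QN$ commute, because the scalar $\lambda$ cancels. They define an action of $\mathbb Z^2$ with coinvariants $M\otimes_\Lambda N$. The functor $M\otimes_Q-$ is exact and takes free $\Lambda$-modules to free $\mathbb C[\mathbb Z^2]$-modules. Hence
$$\operatorname{Tor}_2^\Lambda(M,N)\cong H_2(\mathbb Z^2,M\otimes_QN)\cong(M\otimes_QN)^{\mathbb Z^2}.$$

Suppose that $\xi$ is a nonzero invariant. The smallest $Q$-subspace $N_0\subseteq N$ with $\xi\in M\otimes_QN_0$ has finite dimension $m\ge1$, and $uN_0=tN_0=N_0$. On the line $\bigwedge_Q^mN_0$, the induced semilinear operators satisfy $ut=\lambda^mtu$. If $u$ and $t$ multiply a basis vector by $a,b\in Q^\times$ respectively, then
$$\rho(b)\,a=\lambda^m\,\tau(a)\,b .$$

Let $a_0w^i$ and $b_0w^j$ be the lowest terms of $a$ and $b$ in $\mathbb C(X)((w))$. Comparing lowest terms gives $q^ja_0=\lambda^mq_0^i\,\tau(a_0)$. By Lemma 2.1(d), $a_0$ is constant. So $q^j=\lambda^mq_0^i$, contradicting multiplicative independence. ∎

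**Proposition 3.2.** $\operatorname{lKdim}A=\operatorname{lKdim}B=\operatorname{gldim}B=n+1$.

*Proof.* The extensions $D\subset A\subset B$ are free. So (F1) and (F4) give
$$n+1=\dim D\le\operatorname{lKdim}A\le\operatorname{lKdim}B\le\operatorname{gldim}B .$$
It remains to bound flat dimensions. We prove by descending induction on $c$:

> If $N$ is a $B$-module with $N_{\mathfrak q}=0$ for all primes $\mathfrak q$ of $D$ of height less than $c$, then $\operatorname{fd}_BN\le n+1$.

For $c=n+2$ we have $N=0$. The case $c=0$ finishes the proof.

For the inductive step, consider the natural map
$$\iota:N\longrightarrow\widetilde N=\bigoplus_{\operatorname{ht}\mathfrak p=c}N_{\mathfrak p}.$$
It lands in the direct sum because, for $v\in N$, the height $c$ primes containing $\operatorname{ann}_Dv$ are minimal over it. It is a map of $B$-modules, where a monomial in $u,t,s_i$ of degree $\gamma$ carries $N_{\mathfrak p}$ to $N_{\gamma(\mathfrak p)}$.

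The map $\iota$ becomes an isomorphism at every prime of height at most $c$. By induction, its kernel and cokernel have flat dimension at most $n+1$. By the long exact sequences of Tor, it suffices to show that $\operatorname{fd}_B\widetilde N\le n+1$.

Let $\Gamma_{\mathfrak p}$ be the stabilizer of $\mathfrak p$. Then $\widetilde N$ is the direct sum of the modules $B\otimes_{D*\Gamma_{\mathfrak p}}N_{\mathfrak p}$, with one $\mathfrak p$ from each orbit. Since $B$ is free over $D*\Gamma_{\mathfrak p}$ and Ore localizations are flat, such a summand has flat dimension at most $\operatorname{gldim}(D_{\mathfrak p}*\Gamma_{\mathfrak p})$.

If $\mathfrak p=0$, this is at most $r+1\le n+1$ by Lemma 3.1. If $\mathfrak p\ne0$, it is at most $\operatorname{ht}\mathfrak p+\operatorname{rank}\Gamma_{\mathfrak p}$ by (F2). By Lemma 2.1(b), either $\Gamma_{\mathfrak p}$ is trivial, or it has rank one and $\operatorname{ht}\mathfrak p\le n$. In both cases the sum is at most $n+1$. ∎

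## 4. Fixed vectors

For a module $N$, write $N^u$ and $N^t$ for the spaces of vectors fixed by $u$ and by $t$.

**Lemma 4.1.** *Let $N$ be an $A$-module.*

(a) *The sum $\sum_{j\in\mathbb Z}t^jDN^u$ is direct.*

(b) *The multiplication map $\bigoplus_{j\in\mathbb Z}D\otimes_{\mathbb C}u^jN^t\to N$ is injective. In particular, $V\mapsto AV$ is strictly order-preserving on subspaces $V\subseteq N^t$.*

*Proof.* (a) The space $N_j=t^jN^u$ is the $\lambda^j$-eigenspace of $u$, and $t^jDN^u=DN_j$. Put $M=\sum_jDN_j$. This is a directed union of finitely generated $D$-submodules $M_0$ with $uM_0=M_0$. The finite set $\operatorname{Ass}_DM_0$ is permuted by $\rho$. So every associated prime of $M$ is vertical, by Lemma 2.1(b).

Suppose that $\sum_j y_j=0$ with $y_j\in DN_j$. It suffices to show that each $y_j$ vanishes in $M_{\mathfrak p}$ for every associated prime $\mathfrak p$. Let $\mathfrak p$ correspond to $Z\times\mathbb C^\times$. Then $u$ acts on $M_{\mathfrak p}$, and $D_{\mathfrak p}$ is a localization of $\mathcal O_{X,Z}[w^{\pm1}]$.

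Choose a unit $f\in D_{\mathfrak p}$ such that $fy_j\in\mathcal O_{X,Z}[w^{\pm1}]N_j$ in $M_{\mathfrak p}$ for all $j$. The automorphism $\rho$ fixes $\mathcal O_{X,Z}$ pointwise, and $\rho(w)=qw$. So $fy_j$ is a sum of eigenvectors of $u$ with eigenvalues in $\lambda^jq^{\mathbb Z}$. These sets are disjoint for distinct $j$. Hence every $fy_j$, and so every $y_j$, is zero in $M_{\mathfrak p}$.

(b) The space $u^jN^t$ is the $\lambda^{-j}$-eigenspace of $t$. As in (a), each associated prime of $M=\sum_jDu^jN^t$ has a finite $\tau$-orbit, and so is zero. Thus $M$ embeds in $Q\otimes_DM$.

Choose a $\mathbb C$-basis of each $u^jN^t$. We must show that their union is linearly independent over $Q$. If it is not, take a shortest relation $\sum_i f_iv_i=0$ with $f_1=1$. Write $tv_i=\mu_iv_i$, where $\mu_i\in\lambda^{\mathbb Z}$.

Apply $t$ and subtract $\mu_1$ times the relation. Minimality gives $\tau(f_i)=(\mu_1/\mu_i)f_i$. By Lemma 2.1(d) and the independence of $\lambda$ and $q_0$, every $f_i$ is constant. This contradicts the linear independence of the $v_i$ over $\mathbb C$.

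The last assertion follows because $AV=\sum_jDu^jV$. ∎

The next lemma uses the projectivity of $X$, through Lemma 2.1(c).

**Lemma 4.2.** *If $N$ is a finitely generated $A$-module, then $N^t$ and $N^u$ are finite-dimensional over $\mathbb C$. Hence $\alpha$, $\beta$ and $u-1$ have finite-dimensional kernels on $N$.*

*Proof.* For $N^t$, this follows from Lemma 4.1(b), since $N$ is noetherian.

For $N^u$, we first claim that every nonzero $C$-module $W$ has a nonzero submodule $W'$ with $\dim(W')^u\le1$.

If $W^u=0$, take $W'=W$. Otherwise choose $0\ne v\in W^u$, and let $\mathfrak p$ be maximal among the associated primes of $Dv$. These finitely many primes are permuted by $\rho$, so $\mathfrak p$ is vertical. Thus
$$W_1=\{y\in Dv:\mathfrak py=0\}$$
is a nonzero $C$-submodule, and each of its nonzero elements has annihilator $\mathfrak p$ in $D$. If $W_1^u=0$, take $W'=W_1$. Otherwise take $W'=Dy$ with $0\ne y\in W_1^u$. Then $W'\cong D/\mathfrak p$ with $u$ acting as $\rho$, and Lemma 2.1(c) proves the claim.

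By the claim, a noetherian $C$-module has a finite filtration in which each factor has a fixed space of dimension at most one. Taking fixed vectors is left exact, so the module has a finite-dimensional fixed space.

By Lemma 4.1(a), the map $W\mapsto AW=\bigoplus_jt^jW$ is strictly order-preserving on the $C$-submodules of $DN^u$. So $DN^u$ is a noetherian $C$-module, and its fixed space $N^u$ is finite-dimensional.

Finally, a product of two operators with finite-dimensional kernels has a finite-dimensional kernel. ∎

## 5. Idealizers

Parts (a), (b) and (d) of the next lemma are standard idealizer arguments; compare [Rb, St, Ro].

**Lemma 5.1.** *Let $\Lambda$ be a left noetherian ring of finite left Krull dimension, and let $L$ be a left ideal with $L\Lambda=\Lambda$. Let $T\subseteq\Lambda$ be a subring containing $L$ as a two-sided ideal. For a $\Lambda$-module $N$, define the $T/L$-module*
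$$h(N)=\{v\in N:Lv=0\}.$$

(a) *$\Lambda$ is a finitely generated projective left $T$-module, and $L$ is a projective right $T$-module. Moreover, $L\otimes_TN\cong N$ for every $\Lambda$-module $N$.*

(b) *$T$ is left noetherian if and only if $h(N)$ is a noetherian $T$-module for every finitely generated $\Lambda$-module $N$.*

(c) *Suppose that $T$ is left noetherian and that $\operatorname{Kdim}_Th(N)\le\operatorname{Kdim}_\Lambda N$ for all such $N$. Then $\operatorname{lKdim}T=\operatorname{lKdim}\Lambda$.*

(d) *If $L\cong\Lambda$ as left $\Lambda$-modules, then the left global dimensions satisfy*
$$\operatorname{gldim}\Lambda\le\operatorname{gldim}T\le\max\big(\operatorname{gldim}\Lambda,\ \operatorname{gldim}(T/L)+2\big).$$

*Proof.* (a) Write $1=\sum_i\ell_iy_i$ with $\ell_i\in L$ and $y_i\in\Lambda$. The identities $b=\sum_i(b\ell_i)y_i$ for $b\in\Lambda$, and $\ell=\sum_i\ell_i(y_i\ell)$ for $\ell\in L$, give dual bases. The map $v\mapsto\sum_i\ell_i\otimes y_iv$ is inverse to the multiplication map $L\otimes_TN\to N$.

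(b) Necessity follows from (a). For sufficiency, let $K$ be a $T$-submodule of a finitely generated $\Lambda$-module $N$. Then $LK\subseteq K$ is a $\Lambda$-submodule, so it is finitely generated over $T$ by (a). Also $K/LK\subseteq h(N/LK)$ is finitely generated. Hence $K$ is finitely generated. Apply this to $N=\Lambda\supseteq T$.

(c) We show by induction on $c=\operatorname{Kdim}_\Lambda N$ that $\operatorname{Kdim}_TN\le c$ for finitely generated $N$. The case $c=-1$ is trivial.

Let $K_0\supseteq K_1\supseteq\cdots$ be $T$-submodules of $N$. Choose $m$ such that $\operatorname{Kdim}_\Lambda(LK_i/LK_{i+1})<c$ for all $i\ge m$, and put $N_0=LK_m$. For $i\ge m$, consider the exact sequence
$$0\to\frac{K_i\cap N_0}{K_{i+1}\cap N_0}\to\frac{K_i}{K_{i+1}}\to\frac{K_i+N_0}{K_{i+1}+N_0}\to0 .$$
The left term is a subquotient of $N_0/LK_{i+1}$, so by induction its Krull dimension over $T$ is less than $c$. The right terms are the factors of a descending chain in $h(N/N_0)$, a module of Krull dimension at most $c$. So almost all of them have Krull dimension less than $c$.

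Thus $\operatorname{Kdim}_TN\le c$, and the reverse inequality is clear. Finally, $\operatorname{lKdim}T=\operatorname{Kdim}_T\Lambda$, because $\Lambda$ is a finitely generated $T$-module containing $T$.

(d) The functor $L\otimes_T-$ is exact and takes projective $T$-modules to projective $\Lambda$-modules. Together with (a), this gives the first inequality.

For the second, let $I$ be a left ideal of $T$. Since $LI$ is a left ideal of $\Lambda$, part (a) gives
$$\operatorname{pd}_T LI\le\max(0,\operatorname{gldim}\Lambda-1).$$
Since $L\cong\Lambda$ is projective over $T$, we have $\operatorname{pd}_T(T/L)\le1$. Hence $\operatorname{pd}_T(I/LI)\le\operatorname{gldim}(T/L)+1$. These two bounds on the pieces of $I$ give the result. ∎

**Proposition 5.2.** *For $\delta\in\{\alpha,\beta,u-1\}$, the ring $R_\delta$ is a noetherian domain, $B\delta B=B$, and $R_\delta/B\delta\cong E$. Moreover,*
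$$\operatorname{lKdim}R_\delta\le n+1+r,\qquad n+1\le\operatorname{gldim}R_\delta\le\max(n+1,r+2).$$

*Proof.* The elements $1,u,t,tu$ are eigenvectors for conjugation by $w$, with distinct eigenvalues. The element $\delta$ is a linear combination of them with nonzero constant term. Hence $A\delta A=A$, and so $B\delta B=B$.

Apply Lemma 5.1 to $T=\mathbb C+A\delta\subset A$. Here $h(N)$ is the kernel of $\delta$ on $N$, which is finite-dimensional for finitely generated $N$ by Lemma 4.2. So $T$ is left noetherian, and $\operatorname{lKdim}T=n+1$ by Proposition 3.2.

Conjugation by $s_i$ preserves $A$ and fixes $\delta$. Therefore
$$R_\delta=\bigoplus_{m\in\mathbb Z^r}Ts^m$$
is an $r$-fold skew Laurent extension of $T$. By (F2), it is left noetherian with left Krull dimension at most $n+1+r$. By (1), it is also right noetherian.

The element $\delta$ is not homogeneous in the $\mathbb Z^2$-graded domain $A$, so it is not a unit. Thus $T/A\delta=\mathbb C$ and $R_\delta/B\delta\cong E$. Now apply Lemma 5.1(d) to $R_\delta\subset B$. ∎

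## 6. The Krull dimensions

The order of the factors in $\delta$ now matters. The element $\alpha$ kills every $u$-fixed vector. In contrast, $\beta$ is injective on the whole submodule that these vectors generate.

**Proposition 6.1.** $\operatorname{lKdim}R_\beta=n+1$.

*Proof.* For a $B$-module $N$, we have
$$h(N)=\{v:\beta v=0\}=\{v:(t-1)v\in N^u\}.$$
By Lemma 5.1(c) and Proposition 3.2, it suffices to prove that
$$\operatorname{Kdim}_Eh(N)\le\operatorname{Kdim}_BN\tag{2}$$
for every finitely generated $N$.

Since $h$ is left exact, the class of modules satisfying (2) is closed under extensions. As $N$ is noetherian, it suffices to show that every nonzero $N$ has a nonzero submodule satisfying (2).

*Case 1: $N^u\ne0$.* By Lemma 4.1(a), we have a nonzero $B$-submodule
$$N'=\bigoplus_{j\in\mathbb Z}t^jDN^u .$$
Here $N^u$ lies in the summand $j=0$. Let $0\ne v\in N'$ have its lowest and highest nonzero components in positions $a\le b$. Then $(t-1)v$ has nonzero components in the distinct positions $a$ and $b+1$. So $(t-1)v\notin N^u$. Thus $h(N')=0$, and $N'$ satisfies (2).

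*Case 2: $N^u=0$.* Then $h(N)=N^t$. For an $E$-submodule $V\subseteq N^t$ we have $BV=AV$. By Lemma 4.1(b), the map $V\mapsto BV$ is strictly order-preserving. So $N$ itself satisfies (2), by (F1). ∎

**Proposition 6.2.** *If $\delta=\alpha$ or $\delta=u-1$, then $\operatorname{lKdim}R_\delta=n+1+r$.*

*Proof.* Put $T=R_\delta$. By Proposition 5.2, only the lower bound remains.

The projection $G\to X$ induces a morphism $\pi:\operatorname{Spec}D\to X$. It is flat by Lemma 2.1(a), and $\pi\circ\rho=\pi$. For a coherent sheaf $\mathcal F$ on $X$, let
$$P(\mathcal F)=H^0(\operatorname{Spec}D,\pi^*\mathcal F).$$
This is a finitely generated $D$-module. It is functorially a $C$-module, with $u$ acting on local sections by $f\otimes y\mapsto\rho(f)\otimes y$. Since $\pi$ is flat and $\operatorname{Spec}D$ is affine, $P$ is exact. Hence
$$\Phi(\mathcal F)=B\otimes_CP(\mathcal F)$$
is an exact functor to finitely generated $B$-modules. These are noetherian over $T$ by Lemma 5.1(a).

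**Claim.** If $\operatorname{Supp}\mathcal F$ contains a subvariety $Z$ of dimension $i$, then $\operatorname{Kdim}_T\Phi(\mathcal F)\ge r+i$.

Suppose first that $Z=\{x\}$. Then $\mathcal F$ surjects onto the skyscraper sheaf $\mathbb C_x$. We have $P(\mathbb C_x)=D/\mathfrak p_x\neq 0$, where $\mathfrak p_x$ is the vertical prime over $x$. The vector $v=1\otimes\bar1\in\Phi(\mathbb C_x)$ is fixed by $u$, so $\delta v=0$. The vectors $s^mv$, for $m\in\mathbb Z^r$, are linearly independent. Hence $Tv\cong T/B\delta\cong E$, which has Krull dimension $r$.

Now let $i>0$. Choose a subvariety $Z'\subset Z$ of dimension $i-1$, with ideal sheaf $\mathcal I\subset\mathcal O_X$. The stalk of $\mathcal F$ at the generic point of $Z'$ does not have finite length. By Nakayama's lemma, the support of $\mathcal I^m\mathcal F/\mathcal I^{m+1}\mathcal F$ therefore contains $Z'$ for every $m$. By induction, every factor of the infinite chain
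$$\Phi(\mathcal F)\supset\Phi(\mathcal I\mathcal F)\supset\Phi(\mathcal I^2\mathcal F)\supset\cdots$$
has Krull dimension at least $r+i-1$ over $T$. This proves the claim.

In particular, $\Phi(\mathcal O_X)=B/B(u-1)$ has Krull dimension at least $r+n$ over $T$. Every factor of the chain
$$B\supset B(u-1)\supset B(u-1)^2\supset\cdots$$
is isomorphic to this module. So $\operatorname{Kdim}_TB\ge r+n+1$. Since $B\cong B\delta$ is a left ideal of $T$, the result follows. ∎

## 7. The global dimension of $S$

For $r<n$, the next statement is already contained in Proposition 5.2. The argument below also covers $r=n$, which is needed for the example of global dimension 2.

**Proposition 7.1.** *The ring $S=R_{u-1}$ has global dimension $n+1$.*

*Proof.* Put $L=B(u-1)$. By Proposition 5.2 and (F3), it suffices to show that $\operatorname{pd}_SW\le n+1$ for each simple $S$-module $W$. Both $B$ and $L$ are projective left $S$-modules. So for a $B$-module $N$ and a module $V$ over $S/L=E$,
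$$\operatorname{pd}_SN\le n+1,\qquad\operatorname{pd}_SV\le\operatorname{pd}_EV+1.\tag{3}$$
If $LW=0$, then (3) gives $\operatorname{pd}_SW\le r+1\le n+1$.

Suppose that $LW\ne0$. Then $W=Ly$ for some $y\in W$, so $W\cong L/K$ for an $S$-submodule $K$ of $L$. Put $N=L/LK$ and $V=K/LK$. Then $N$ is a finitely generated $B$-module, $V\subseteq N^u$, and $W\cong N/V$. No nonzero vector of $W$ is killed by $L$, so $V=N^u$. This is a finitely generated $E$-module by Lemma 5.1(b).

The $B$-module $N$ is simple. Indeed, a nonzero $B$-submodule $N'$ satisfies $LN'=N'$, so it is not contained in $V$. Hence $N'+V=N$, and $N=LN=LN'=N'$.

*Case 1: $V$ has no simple $E$-submodule.* Then $V$ has positive depth at each maximal ideal in its support. The Auslander–Buchsbaum formula gives $\operatorname{pd}_EV\le r-1$. By (3),
$$\operatorname{pd}_SW\le\max(n+1,r+1)=n+1 .$$

*Case 2: some $0\ne v\in V$ is killed by a maximal ideal $\mathfrak m=(s_1-\chi_1,\dots,s_r-\chi_r)$ of $E$.* The proper ideal $\operatorname{ann}_Dv$ is fixed by $\sigma_1$, so it is zero by Lemma 2.1(b). By simplicity and Lemma 4.1(a),
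$$N=Bv=\bigoplus_jt^jDv,\qquad DN^u=Dv .$$
It follows that $\operatorname{ann}_Bv=L+B\mathfrak m$. Also $V=D^\rho v=\mathbb Cv$, by Lemma 2.1(c). Therefore
$$W\cong B/(\mathbb C+L+B\mathfrak m)=B/(S+B\mathfrak m)\cong(B/S)\otimes_EE/\mathfrak m .$$

The $(S,E)$-bimodule
$$B/S=\bigoplus_{m\in\mathbb Z^r}\big(A/(\mathbb C+A(u-1))\big)s^m$$
is free as a right $E$-module. As a left $S$-module it has projective dimension at most one. Tensoring it with the Koszul resolution of $E/\mathfrak m$ gives a resolution of $W$ of length $r$ by finite direct sums of copies of $B/S$. Hence $\operatorname{pd}_SW\le r+1\le n+1$. ∎

## 8. Finite generation and the main theorems

**Lemma 8.1.** *Each $R_\delta$ is a finitely generated $\mathbb C$-algebra of finite Gelfand–Kirillov dimension.*

*Proof.* The algebra $B$ is generated by $u^{\pm1},t^{\pm1},s_i^{\pm1}$ together with finitely many generators of $\mathcal O(U)$. Call all these generators $b_j$.

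For finite generation of $R_\delta$ we use the Artin–Tate argument. Let $y_0=1,y_1,\dots,y_k$ generate $B$ as a left $R_\delta$-module. Write $y_ib_j=\sum_lc_{ijl}y_l$ with $c_{ijl}\in R_\delta$, and let $T'$ be the algebra generated by the $c_{ijl}$. Then $\sum_lT'y_l$ is a right ideal of $B$ containing $1$, so it equals $B$. Hence $R_\delta=E+B\delta$ is generated by the $c_{ijl}$, the $y_l\delta$ and the $s_i^{\pm1}$.

It remains to show that $B$ has polynomial growth. The connected group $G$ acts on $\overline G=X\times\mathbb P^1$. Choose an ample effective divisor $H$ on $\overline G$ that bounds the poles of our generators of $\mathcal O(U)$. Let $\Gamma_m$ be the ball of radius $m$ in $\Gamma$, and put $H_m=m\sum_{\gamma\in\Gamma_m}\gamma H$.

A word of length at most $m$ in the $b_j$ is an element of $H^0(\overline G,\mathcal O(H_m))$ times a monomial in $u,t,s_i$ whose degree lies in $\Gamma_m$. So these words span a space of dimension at most $|\Gamma_m|\,h^0(H_m)$.

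The divisor $H_m$ is numerically equivalent to $m|\Gamma_m|H$, and $|\Gamma_m|=O(m^{r+2})$. Since $-K_{\overline G}$ is nef, Kodaira vanishing gives $h^0(H_m)=\chi(\mathcal O(H_m))$. By Riemann–Roch, this is bounded by a polynomial in $m$. ∎

**Proof of Theorems A and B.** Put $n=d-1$ and $r=e-d$, so that $1\le r\le n$. Let $R=R_\alpha$ and $S=R_{u-1}$. By Proposition 5.2 and Lemma 8.1, both are finitely generated noetherian domains of finite Gelfand–Kirillov dimension.

Proposition 6.2 gives $\operatorname{lKdim}R=n+1+r=e$. By (1) and Proposition 6.1,
$$\operatorname{rKdim}R=\operatorname{lKdim}\overline R_\beta=n+1=d .$$
The assertions about $\operatorname{gldim}R$ follow from Proposition 5.2, because $r+2\le d+1$ always, and $r+2\le d$ when $e\le2d-2$.

By Proposition 6.2 and (1), $S$ has Krull dimension $e$ on both sides. By Proposition 7.1, it has global dimension $d$. ∎

These examples do not decide whether Krull dimension one is a symmetric condition. Nor do they decide whether a noetherian ring of finite global dimension must have finite Krull dimension.

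## References

[ASZ] K. Ajitabh, S. P. Smith, J. J. Zhang, *Injective resolutions of some regular rings*, J. Pure Appl. Algebra 140 (1999).

[BW] K. A. Brown, R. B. Warfield, Jr., *Krull and global dimensions of fully bounded Noetherian rings*, Proc. Amer. Math. Soc. 92 (1984), 169–174.

[Ch] A. W. Chatters, *The restricted minimum condition in Noetherian hereditary rings*, J. London Math. Soc. (2) 4 (1971).

[Ek] E. K. Ekström, *The Auslander condition on graded and filtered Noetherian rings*, in Lecture Notes in Math. 1404, Springer, 1989.

[GL] K. R. Goodearl, T. H. Lenagan, *Krull dimension of differential operator rings III: noncommutative coefficients*, Trans. Amer. Math. Soc. 275 (1983).

[GS] K. R. Goodearl, L. W. Small, *Krull versus global dimension in Noetherian P.I. rings*, Proc. Amer. Math. Soc. 92 (1984), 175–178.

[GW] K. R. Goodearl, R. B. Warfield, Jr., *An Introduction to Noncommutative Noetherian Rings*, 2nd ed., Cambridge Univ. Press, 2004.

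[Ja] A. V. Jategaonkar, *A counter-example in ring theory and homological algebra*, J. Algebra 12 (1969).

[Le] T. Levasseur, *Some properties of non-commutative regular graded rings*, Glasgow Math. J. 34 (1992).

[MR] J. C. McConnell, J. C. Robson, *Noncommutative Noetherian Rings*, revised ed., Amer. Math. Soc., 2001.

[NS] T. A. Nevins, S. J. Sierra, *Naïve blowups and canonical birationally commutative factors*, arXiv preprint, 2012.

[Rb] J. C. Robson, *Some constructions of rings of finite global dimension*, Glasgow Math. J. 26 (1985).

[Ro] D. Rogalski, *Idealizer rings and noncommutative projective geometry*, J. Algebra 279 (2004).

[Sh] L. Shaul, *Gorenstein symmetry can fail for noetherian rings*, arXiv:2611.32871.

[Si] S. J. Sierra, *Geometric idealizers*, arXiv:0809.3971.

[St] J. T. Stafford, *On the ideals of a Noetherian ring*, Trans. Amer. Math. Soc. 289 (1985).
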